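\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{problem}{Problem}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\Proof}{\noindent{\bf Proof.~~}}
\newcommand{\eproof}{\hfill\rule{2.2mm}{3.0mm}\medskip}
\numberwithin{equation}{section}
\def\bC{\mathbb{C}}
\def\hC{\widehat{\mathbb{C}}}
\def\bZ{\mathbb{Z}}
\def\sF{\mathcal{F}}
\def\sG{\mathcal{G}}
\def\sH{\mathcal{H}}
\def\ind{\operatorname{ind}}
\def\diam{\operatorname{diam}}

\begin{document}

\title{Lipschitz equivalence of fractal squares that are Sierpi\'nski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Totally disconnected fractal squares with the same base and the same number of digits are all Lipschitz equivalent, no matter how their pieces touch. We show that the opposite happens once the touching produces a Sierpi\'nski carpet. Every bi-Lipschitz map, and even every quasisymmetric map, between two fractal squares homeomorphic to the Sierpi\'nski carpet is one of the eight symmetries of the square. This classifies these sets completely. The rigidity was known for carpets that contain the boundary of the square and have polygonal holes. Here there is no condition on the digit sets, and we also prove a local version. The proof is based on a finite set of \emph{charts}, on which subdivision and passage to a neighboring piece act as permutations.
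\end{abstract}
\maketitle

\section{Introduction}

\subsection{\emph{Motivation}}

Two compact sets $E$ and $F$ are \emph{Lipschitz equivalent}, written $E\sim F$, if some bijection $E\to F$ changes all distances by a bounded factor. For self-similar sets with disjoint pieces the equivalence class depends only on the contraction ratios, and Falconer and Marsh \cite{FM} found algebraic constraints on these ratios. When the pieces touch, one would like to know how much of the touching a bi-Lipschitz map can detect.

On the line it often detects nothing. Answering a question of David and Semmes \cite{DS}, Rao, Ruan and Xi \cite{RRX} proved that the $\{1,4,5\}$-set is equivalent to the $\{1,3,5\}$-set. Ruan, Wang and Xi \cite{RWX} treated any number of branches. They showed in particular that, for commensurable ratios, a set with touching intervals is equivalent to its dust-like counterpart.

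The standard test case in the plane is the following family. Identify the plane with $\bC$ and let $Q$ be the closed unit square. Given $n\ge2$ and a nonempty digit set $D\subset\{a+b\,\mathrm{i}:\ a,b=0,\dots,n-1\}$, the \emph{fractal square} $K$ is the attractor of the maps
\[
\varphi_a(z)=(z+a)/n,\qquad a\in D.
\]
Xi and Xiong \cite{XX} proved that totally disconnected fractal squares with the same $n$ and the same number of digits are Lipschitz equivalent. The connected case is much harder. Ruan and Wang \cite{RW} settled it for $n=3$ with one or two digits removed, using topological invariants among other tools. Such invariants cannot help with the next problem.

\begin{problem}\label{prob}
Let $K$ and $K'$ be fractal squares homeomorphic to the Sierpi\'nski carpet. When is $K\sim K'$?
\end{problem}

The same question has been studied for a larger class of maps. An embedding $f$ is \emph{$\eta$-quasisymmetric}, where $\eta$ is a homeomorphism of $[0,\infty)$, if
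\[
\frac{|f(x)-f(y)|}{|f(x)-f(z)|}\le\eta\Big(\frac{|x-y|}{|x-z|}\Big)
\]
for all distinct $x,y,z$. Bi-Lipschitz maps are quasisymmetric. Bonk and Merenkov \cite{BM1,BM2} proved that the standard carpets, where $n$ is odd and the central digit is removed, are pairwise quasisymmetrically inequivalent and have only isometries as quasisymmetric self-maps. Zeng and Su \cite{ZS} studied a further family. The closest earlier result is the recent theorem of Wang and Wen \cite{WW}. They consider patterns whose removed squares form Jordan polygons with disjoint closures in the interior of $Q$, and prove that every quasisymmetric map between two such carpets is a symmetry of the square.

In all these cases $K$ contains $\partial Q$. Its pieces then meet along whole sides, and its holes are polygons. In a general carpet the pieces meet in Cantor sets, the holes have fractal boundaries, and the approximations may be only one square wide at every level. In this paper we solve Problem~\ref{prob}, and its quasisymmetric version, for all digit sets.

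\subsection{\emph{Notations and Examples}}

From now on a \emph{carpet} means a fractal square homeomorphic to the standard Sierpi\'nski carpet. Objects attached to a second carpet $K'$ carry a prime.

A \emph{square of level $k$} is a set $n^{-k}(Q+m)$ with $m\in\bZ[\mathrm i]$. For a word $u=a_1\cdots a_k\in D^k$ put $\varphi_u=\varphi_{a_1}\circ\cdots\circ\varphi_{a_k}$, $Q_u=\varphi_u(Q)$ and $K_u=\varphi_u(K)$. We call $K_u$ a \emph{cell} of level $k$. Inside the open square $\operatorname{int}Q_u$ the sets $K$ and $K_u$ coincide.

Let $e_d=\mathrm i^d$ for $d\in\bZ/4\bZ$. Two cells of level $k$ are \emph{adjacent} if their squares share a side. We write $v=u+e$ when $Q_v=Q_u+n^{-k}e$ with $e=e_d$. A \emph{block} consists of four cells of the same level whose squares have a common vertex. A carpet is \emph{thin} if it has no block at any level.

Let $\Lambda$ be the group of homotheties $z\mapsto n^jz+t$ with $j\in\bZ$ and $t\in\bZ[1/n,\mathrm i]$. Each $\psi\in\Lambda$ maps squares of sufficiently high level onto grid squares. We call $\psi(K)$ a \emph{copy} of $K$, and the images of the cells of $K$ its cells.

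\begin{example}
Let $n=5$ and let $D$ consist of the digits $a+b\,\mathrm i$ for which $a$ or $b$ lies in $\{1,3\}$. Let $Y\subset[0,1]$ be the Cantor set with base $5$ digits $1$ and $3$. Then $K$ contains the grid $G=(Y\times[0,1])\cup([0,1]\times Y)$.

No point disconnects $G$, and $G$ shares segments with every $\varphi_a(G)$. So no point disconnects the dense subset $\bigcup_u\varphi_u(G)$ of $K$, and no point disconnects a cell. Two cells of the same level that meet do so in a Cantor set. Hence $K$ is a nowhere dense, locally connected continuum without local cut points, that is, a carpet \cite{Wh}. It is thin, and it meets each side of $Q$ in a Cantor set. None of the results quoted above applies to it.
\end{example}

\subsection{\emph{Statement of Results}}

Our main theorem is the following.

\begin{thm}\label{thm:main}
Let $K$ be a carpet and let $K'$ be any fractal square. Then every quasisymmetric homeomorphism from $K$ onto $K'$ is the restriction of a symmetry of $Q$.
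\end{thm}

It gives a classification that can be read from the digit sets.

\begin{corol}\label{cor:class}
For a carpet $K$ and a fractal square $K'$ the following are equivalent.
\begin{enumerate}
\item $K\sim K'$.
\item $K$ and $K'$ are quasisymmetrically equivalent.
\item There are $p,q\ge1$ with $n^p=(n')^q$ such that a symmetry of $Q$ carries the squares $Q_u$, $u\in D^p$, onto the squares $Q'_v$, $v\in(D')^q$.
\end{enumerate}
\end{corol}

Thus, for a fixed base, a Lipschitz class of carpets contains at most eight digit sets. We deduce Theorem~\ref{thm:main} from a local statement.

\begin{thm}\label{thm:local}
Let $K$ and $K'$ be carpets and let $U\subset\bC$ be an open set with $U\cap K$ connected. Let $h:U\to\bC$ be a quasiconformal embedding, of either orientation, with $h^{-1}(K')=U\cap K$. Then $h$ agrees on $U\cap K$ with an affine map.
\end{thm}

The local theorem also separates carpets from the fractals of conformal dynamics. For standard carpets and postcritically finite maps, the first assertion below is in \cite{BM2}.

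\begin{corol}\label{cor:julia}
No carpet is quasisymmetrically equivalent to the Julia set of a rational map of degree at least two, or to the boundary of a hyperbolic group.
\end{corol}

Some topological hypothesis is needed, by the theorem of Xi and Xiong. We make no claim about connected fractal squares with local cut points.

The analytic input is Bonk's uniformization theorem \cite{Bo} and Merenkov's rigidity theorems for Schottky maps \cite{M1,M2}. The idea of rescaling a map and showing that the rescalings stabilize comes from \cite{BLM,M3,BM2}. Schottky maps are also used in \cite{WW}. Starting from this idea, we show that subdivision and passage to an adjacent cell permute the finitely many rescalings, and that a map is affine once the horizontal and vertical passages commute. Commutation is immediate if there is a block. For thin carpets we obtain it from an invariant notion of size and from a winding argument. These two steps are modeled on the transfer homomorphism of group theory and on Hopf's proof of the Umlaufsatz.

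Section~2 collects the geometric and analytic preliminaries. Section~3 introduces charts and treats carpets with a block. Section~4 treats thin carpets, and Section~5 proves the results stated above.

\section{Carpets and admissible maps}

\subsection{\emph{Cells and holes}}

Let $K$ be a carpet. We recall some classical facts \cite{Wh}. The components of $\hC\setminus K$, called \emph{holes}, are Jordan domains with pairwise disjoint closures and diameters tending to zero. Their boundaries are the \emph{peripheral circles}. The set $K$ is locally connected and has no local cut points. By Moore's theorem, collapsing each closed hole to a point gives a sphere. Hence, if we remove from $K$ all peripheral circles and a countable set, what remains is connected and dense in $K$. So is every larger subset of $K$.

Let $O$ be the boundary of the unbounded hole, and let $\Omega$ be the bounded Jordan domain with boundary $O$. Since $K\cap\partial Q\subset O$, both $K\cap\Omega$ and $K\cap\operatorname{int}Q$ are connected and dense in $K$.

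\begin{lemma}\label{lem:cells}
\begin{enumerate}
\item $K\cap(K+e_d)$ is uncountable for every $d$.
\item Any two cells of the same level are joined by a chain of adjacent cells.
\item If both contain a point $z$, the chain can be chosen among the cells containing $z$.
\end{enumerate}
\end{lemma}
\Proof
If (1) failed, a vertical or horizontal grid line would split $K$ into two unions of cells with countable intersection. If (2) failed, $K$ would split into two unions of cells with finite intersection. Both are impossible. If (3) failed, $z$ would lie in exactly two cells, meeting only at $z$, and would be a local cut point.
\eproof

\begin{lemma}\label{lem:quasi}
The peripheral circles of $K$ are uniform quasicircles. They are also uniformly relatively separated: there is $\delta>0$ such that the distance between any two of them is at least $\delta$ times the smaller diameter.
\end{lemma}
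\Proof
We claim that some $\delta>0$ has the following property. If $x,y$ lie on peripheral circles of diameter at least $r$ and $|x-y|\le\delta r$, then $x$ and $y$ are joined by a peripheral arc of diameter at most $r$. The separation follows at once from this. Taking $r=|x-y|/\delta$ gives Ahlfors' bounded turning condition with a uniform constant.

Suppose the claim fails for $x_j,y_j,r_j$ with $|x_j-y_j|/r_j\to0$. Choose $s_j=n^{-k_j}$ with $s_j\le r_j/2<ns_j$. Let $B_j$ be the interior of a $3\times3$ array of squares of level $k_j$ whose central square contains $x_j$. After passing to a subsequence, the cells occupy the same positions in all these arrays. The homothety $\psi_j:B_j\to B_1$ then maps $K\cap B_j$ onto $K\cap B_1$. It and its inverse take peripheral arcs to peripheral arcs, because such an arc lies in the closure of a nearby connected piece of a hole.

For large $j$, each of $x_j,y_j$ lies on a peripheral arc in $B_j$ of diameter at least $s_j/2$. So $\psi_j(x_j)$ and $\psi_j(y_j)$ lie on the finitely many peripheral circles of diameter at least $s_1/2$. Their distance tends to zero. Hence they eventually lie on the same circle and are joined by arcs whose diameters tend to zero. Applying $\psi_j^{-1}$ gives a contradiction.
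\eproof

\subsection{\emph{Schottky maps}}

We quote two results. Quasiconformal maps preserve orientation unless we say otherwise.

\begin{thm}[{\cite[Theorem 1.1 and Proposition 5.1]{Bo}}]\label{thm:bonk}
Let $X\subset\hC$ be a Sierpi\'nski carpet whose peripheral circles are uniform quasicircles.
\begin{enumerate}
\item Every $\eta$-quasisymmetric embedding of $X$ in $\hC$ extends to a quasiconformal homeomorphism of $\hC$, of either orientation, with dilatation depending only on $\eta$ and $X$.
\item If the peripheral circles are uniformly relatively separated, some quasiconformal homeomorphism of $\hC$ maps all of them to round circles.
\end{enumerate}
\end{thm}

A \emph{Schottky set} $S$ is the complement in $\hC$ of a union of at least three round open discs with disjoint closures. It is \emph{locally porous} if, with locally uniform constants, every small ball centered on $S$ meets one of these discs of comparable radius. Such a set has zero area. A \emph{Schottky map} is a local homeomorphism between relatively open subsets of Schottky sets whose complex derivative, taken along the set, exists and is continuous and nonzero.

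\begin{thm}[Merenkov]\label{thm:mer}
Let $S,S'\subset\bC$ be locally porous Schottky sets, and let $U$ be open with $U\cap S$ connected.
\begin{enumerate}
\item A quasiconformal embedding $\sigma:U\to\bC$ with $\sigma^{-1}(S')=U\cap S$ restricts to a Schottky map.
\item Two Schottky maps $U\cap S\to S'$ are equal if they agree on a set with an accumulation point in $U\cap S$.
\item Assume that some Schottky map $U\cap S\to S$ other than the identity has a fixed point. Let Schottky maps $\sigma_j:U\cap S\to S'$ converge locally uniformly to $\sigma$. If $\sigma$ and all $\sigma_j$ are homeomorphisms onto relatively open subsets of $S'$, then $\sigma_j=\sigma$ for large $j$.
\end{enumerate}
\end{thm}

Part (1) is derived from \cite[Theorem 1.2]{M1} in \cite[Section 2]{M3}. Part (2) is \cite[Corollary 4.2]{M2}, and part (3) combines \cite[Theorems 4.1 and 5.2]{M2}.

For each carpet $K$ fix a quasiconformal homeomorphism $\beta$ of $\bC$ such that $\beta(K)$ is a Schottky set. It exists by Lemma~\ref{lem:quasi} and Theorem~\ref{thm:bonk}. Every cell surrounds a hole of comparable diameter and $\beta$ is quasisymmetric, so $\beta(K)$ is locally porous.

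Call a quasiconformal embedding $h:U\to\bC$ \emph{admissible} from $K$ to $K'$ if $h^{-1}(K')=U\cap K$. In that case $\beta'h\beta^{-1}$ restricts to a Schottky map.

\begin{prop}\label{prop:rigid}
\begin{enumerate}
\item Let $U\cap K$ be connected. Two admissible maps on $U$ agree on $U\cap K$ if they agree on a subset with an accumulation point in $U\cap K$.
\item If admissible maps $h_j$ on $\Omega$ converge locally uniformly to an admissible map $h$, then $h_j=h$ on $K\cap\Omega$ for large $j$.
\end{enumerate}
\end{prop}
\Proof
Apply Theorem~\ref{thm:mer}. For (2), the required map with a fixed point is $\beta\varphi_w\beta^{-1}$, where $w$ is any word with $Q_w\subset\Omega$.
\eproof

\subsection{\emph{Continuation of homotheties}}

A homothety that preserves $K$ in one place need not preserve it elsewhere. So the next lemma does not follow directly from Proposition~\ref{prop:rigid}.

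\begin{lemma}\label{lem:cont}
Let $V\cap K$ be connected, let $h:V\to\bC$ be admissible from $K$ to $K$, and let $\psi\in\Lambda$. If $h=\psi$ on a nonempty relatively open subset of $V\cap K$, then $h=\psi$ on $V\cap K$.
\end{lemma}
\Proof
Let $Z$ be the relative interior of $\{h=\psi\}$ in $V\cap K$. Let $z\in V\cap K$ lie in the closure of $Z$. It suffices to prove that $z\in Z$. Fix $k$ so large that the squares of level $k$ containing $z$ lie in $V$ and are mapped by $\psi$ onto squares of nonnegative level.

The cells of level $k$ containing $z$ form a neighborhood of $z$ in $K$. So for one of them, say $K_u$, the open square $\operatorname{int}Q_u$ meets $Z$. Then $\psi(\operatorname{int}Q_u)$ meets $K$. Hence $\psi(K_u)$ is a cell and $\psi$ is admissible on $\operatorname{int}Q_u$. Proposition~\ref{prop:rigid}(1) gives $h=\psi$ on $K_u$.

Now let $K_v\ni z$ be adjacent to $K_u$. Choose a point $p\in K_u\cap K_v$ that is not a vertex of $Q_u$. Since $h$ is injective, it maps the points of $K_v\setminus K_u$ near $p$ to points of $K\setminus\psi(K_u)$ near $\psi(p)$. Therefore $\psi(K_v)$ is also a cell, and $\psi$ is admissible on $R=\operatorname{int}(Q_u\cup Q_v)$. The set $R\cap K$ is the union of two connected sets containing $p$. So Proposition~\ref{prop:rigid}(1) gives $h=\psi$ on $K_v$.

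By Lemma~\ref{lem:cells}(3) this reaches all cells containing $z$. Thus $z\in Z$.
\eproof

\section{Charts and a sufficient condition for rigidity}

Throughout this section $K$ and $K'$ are carpets, possibly equal.

\subsection{\emph{The family $\sF$}}

\begin{defi}
A \emph{chart} is the restriction to $K$ of a quasiconformal homeomorphism $f$ of $\bC$ such that, for some $\psi\in\Lambda'$,
\begin{equation}\label{eq:chart}
f(K\cap\Omega)=\psi(K')\cap f(\Omega).
\end{equation}
The set of all charts is denoted by $\sF=\sF(K,K')$.
\end{defi}

We assume that $\sF$ is nonempty. The group $\Lambda'$ acts freely on $\sF$ by composition on the left, and we call its orbits \emph{classes}. For a word $u$ put $T_uf=f\circ\varphi_u$. This defines a $\Lambda'$-equivariant map of $\sF$ into itself, with $T_{uv}=T_vT_u$.

If \eqref{eq:chart} holds and $g\in\sF(K',K')$, then $g\psi^{-1}f\in\sF$. Also, $f^{-1}$ restricted to a small cell of $\psi(K')$ in $f(\Omega)$ gives, after rescaling, a chart in $\sF(K',K)$.

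\begin{lemma}\label{lem:inj}
Two charts that agree on a nonempty relatively open subset of $K$ are equal. In particular, each $T_u$ is injective.
\end{lemma}
\Proof
Let $f,\tilde f$ satisfy \eqref{eq:chart} with $\psi,\tilde\psi$. Apply Lemma~\ref{lem:cont}, for the carpet $K'$, to the map $\tilde\psi^{-1}\tilde ff^{-1}\psi$ on $\psi^{-1}f(\Omega)$ and the homothety $\tilde\psi^{-1}\psi$.
\eproof

\begin{prop}\label{prop:finite}
There are only finitely many classes. Consequently each $T_u$ is a bijection of $\sF$.
\end{prop}
\Proof
We first show that, for fixed $\eta$, the $\eta$-quasisymmetric charts fall into finitely many classes. Suppose that $f_1,f_2,\dots$ are such charts in distinct classes. We may assume that they satisfy \eqref{eq:chart} with $\psi=\mathrm{id}$.

Let $k_j\ge0$ be maximal with $\diam f_j(K)\le2(n')^{-k_j}$. Then $f_j(\overline\Omega)$ lies in the interior of a $7\times7$ array of squares of level $k_j$. After passing to a subsequence, the cells of $K'$ occupy the same positions in all these arrays. Let $\psi_j\in\Lambda'$ map the $j$th array onto the first. The maps $g_j=\psi_jf_j$ are admissible on $\Omega$, and the sets $g_j(K)$ are uniformly bounded with diameters bounded below.

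By Theorem~\ref{thm:bonk}(1), the restrictions $g_j|_K$ extend to uniformly quasiconformal maps $G_j$ of the sphere. Since $G_j$ and $g_j$ agree on $K$, they have the same orientation and map each hole onto the same domain. So $G_j$ is admissible on $\Omega$. A subsequence converges uniformly, together with the inverses, to a quasiconformal homeomorphism, which is therefore admissible on $\Omega$. By Proposition~\ref{prop:rigid}(2) this subsequence is eventually constant on $K$. This is a contradiction.

It remains to find one $\eta$ that works for all charts. Let $f$ be a chart, again with $\psi=\mathrm{id}$. Fix a word $w$ with $Q_w\subset\Omega$, and let $x$ be the fixed point of $\varphi_w$. The charts $T_w^kf$ have a common distortion function, and $T_w$ is injective on classes. So $T_w^kf$ lies in the class of $f$ for infinitely many $k$.

Given distinct $y_1,y_2,y_3\in K$, put $y_i^k=\varphi_w^k(y_i)$. The mutual distances of the points $\beta(y_i^k)$ are at least a constant times their distances to $\beta(x)$. The Schottky map $\beta'f\beta^{-1}$ has a nonzero derivative at $\beta(x)$. It therefore changes the ratios of these mutual distances by factors tending to $1$. Let $\eta_1$ and $\eta_2$ be distortion functions of $\beta$ and $(\beta')^{-1}$. Along the above values of $k$,
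\[
\frac{|f(y_1)-f(y_2)|}{|f(y_1)-f(y_3)|}
=\frac{|f(y_1^k)-f(y_2^k)|}{|f(y_1^k)-f(y_3^k)|}
\le\eta_2\Big((1+o(1))\,\eta_1\Big(\frac{|y_1-y_2|}{|y_1-y_3|}\Big)\Big).
\]
Thus every chart is $\eta_2\circ\eta_1$-quasisymmetric.
\eproof

\begin{remark}\label{rem:back}
Each $T_a$ permutes the finite set of classes. So if a $\Lambda'$-invariant property of charts passes from $f$ to $T_af$, then it also passes from $T_af$ back to $f$.
\end{remark}

\subsection{\emph{Passing to an adjacent cell}}

\begin{lemma}\label{lem:E}
For each $e=e_d$ there is a $\Lambda'$-equivariant bijection $E_e$ of $\sF$ such that $T_{u+e}=E_eT_u$ for all adjacent words $u$ and $u+e$. Moreover, suppose that $h$ is a quasiconformal homeomorphism of $\bC$ which is admissible on a neighborhood of $Q_u\cup Q_{u+e}$. Then $h\varphi_{u+e}=E_e(h\varphi_u)$.
\end{lemma}
\Proof
Let $h$ be admissible near $Q_u\cup Q_{u+e}$, and let $\tilde h$ be admissible near $Q_v\cup Q_{v+e}$. Suppose that $\tilde h\varphi_v=\psi h\varphi_u$ on $K$ for some $\psi\in\Lambda'$. The map $\tilde h\varphi_v\varphi_u^{-1}h^{-1}$ is admissible from $K'$ to $K'$ on $h(\operatorname{int}(Q_u\cup Q_{u+e}))$, and this domain meets $K'$ in a connected set. By Lemma~\ref{lem:cont} the map agrees with $\psi$ on that set. Hence $\tilde h\varphi_{v+e}=\psi h\varphi_{u+e}$ on $K$.

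It follows that $E_e=T_{u+e}T_u^{-1}$ is the same for all adjacent pairs whose squares lie in $\Omega$, and that the last assertion holds. For an arbitrary adjacent pair choose $w$ with $Q_w\subset\Omega$. Then $T_{u+e}T_u^{-1}=T_{w(u+e)}T_{wu}^{-1}=E_e$.
\eproof

Define
\[
D_d=\{a\in D:\ a-(n-1)e_d\in D\}.
\]
Let $P_d$ be the attractor of $\{\varphi_a:a\in D_d\}$. We call it the \emph{port} of $K$ in direction $d$. It lies on the side of $Q$ with outward normal $e_d$, and $P_{d+2}=P_d-e_d$.

We have $P_d\subset K\cap(K+e_d)$. The difference of these two sets is countable, since only countably many numbers have two expansions in base $n$. By Lemma~\ref{lem:cells}(1), $D_d$ has at least two elements. Hence $P_d$ is exactly the set of condensation points of $K\cap(K+e_d)$.

Let $e=e_d$ and $a\in D_d$. If $u$ and $u+e$ are adjacent, so are $ua$ and $(u+e)(a-(n-1)e)$. Lemma~\ref{lem:E} therefore gives $E_{-e}=E_e^{-1}$ and
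\begin{equation}\label{eq:rel}
\begin{aligned}
T_{a+e}&=E_eT_a&&\text{if }a,\,a+e\in D,\\
E_eT_a&=T_{a-(n-1)e}E_e&&\text{if }e=e_d,\ a\in D_d.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:shift}
Let $T_a$ and $E_e$ be bijections of a set $\sG$ that satisfy $E_{-e}=E_e^{-1}$ and \eqref{eq:rel}. Suppose that the $E_e$ commute, so that they define an action $m\mapsto E^m$ of $\bZ[\mathrm i]$.
\begin{enumerate}
\item $T_aE^m=E^{nm}T_a$ for all $a\in D$ and $m\in\bZ[\mathrm i]$.
\item Suppose that $\sG$ is a finite disjoint union of ordered sets isomorphic to $\bZ$, which the $T_a$ permute by order isomorphisms. If $E^m$ maps each of these sets onto itself and preserves its order, then $E^m$ is the identity.
\end{enumerate}
\end{lemma}
\Proof
By Lemma~\ref{lem:cells}(2) and the first relation, $T_a=E^{a-b}T_b$ for all $a,b\in D$. Take $a\in D_d$ and $b=a-(n-1)e_d$. The second relation then reads $E_{e_d}^nT_b=T_bE_{e_d}$. Multiplying on the left by powers of $E$ gives the same identity for every digit. This proves (1).

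In (2), $E^m$ is a shift by an integer $s(c)$ on each of the ordered sets $c$. By (1), $s(c)=n\,s(T_ac)$. Choosing $c$ so that $|s(T_ac)|$ is maximal shows that all the shifts vanish.
\eproof

\subsection{\emph{Commutation and affine charts}}

\begin{prop}\label{prop:affine}
If the operators $E_e$ commute on $\sF$, then every chart is the restriction of an affine map.
\end{prop}
\Proof
Choose $M\ge1$ such that $E^{Mm}$ fixes every class, for all $m\in\bZ[\mathrm i]$. Modulo the translations in $\Lambda'$, each class is a copy of $\bZ$, ordered by the size of the image. Lemma~\ref{lem:shift}(2) shows that $E^{Mm}f$ is a translate of $f$. By equivariance the translation vector is additive in $m$. So there is a real-linear map $L_f$ with
\[
E^{Mm}f=f+L_f(Mm).
\]
Lemma~\ref{lem:shift}(1) gives $L_{T_af}=L_f/n$.

Let $u,v\in D^k$ satisfy $Q_v=Q_u+n^{-k}Mm$. By Lemma~\ref{lem:cells}(2) we have $T_v=E^{Mm}T_u$. Hence
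\[
f(\varphi_vx)-f(\varphi_ux)=n^{-k}L_f(Mm)=L_f(\varphi_vx-\varphi_ux),\qquad x\in K.
\]
Thus the continuous function $f-L_f$ takes the same values on $K_u$ and on $K_v$. Its range on $K$ is therefore covered by its images of at most $M^2$ cells of level $k$. The diameters of these images tend to zero as $k\to\infty$, and the range is connected. So $f-L_f$ is constant.
\eproof

\begin{corol}\label{cor:block}
If $K$ or $K'$ has a block, then every chart is affine.
\end{corol}
\Proof
Suppose that $K$ has a block with lower left cell $K_u$. Then $E_1E_{\mathrm i}T_u=E_{\mathrm i}E_1T_u$. Since $T_u$ is surjective, Proposition~\ref{prop:affine} applies.

If $K'$ has a block, then all charts in $\sF(K',K)$ are affine. So for each $f\in\sF$ some $T_uf$ is affine, and $f$ is affine by Remark~\ref{rem:back}.
\eproof

\section{Thin carpets}

In this section both $K$ and $K'$ are thin and $\sF(K,K')$ is nonempty. Our aim is to prove that the $E_e$ commute. The lemmas also apply to the pair $(K',K')$, and we shall need them for that pair.

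\subsection{\emph{Charts preserve ports}}

Order $P_d$ in the direction $e_{d+1}$, that is, counterclockwise along $\partial Q$. This is also the order in which its points occur along $O$. No two digits of $D_d$ are adjacent, since otherwise two adjacent cells would contain a block. Hence the sets $\varphi_a(P_d)$, $a\in D_d$, are pairwise disjoint, relatively open intervals of the ordered Cantor set $P_d$.

\begin{lemma}\label{lem:port}
Let $f$ be a chart and let $d\in\bZ/4\bZ$. There are $\psi\in\Lambda'$ satisfying \eqref{eq:chart} and a direction $d'$ such that:
\begin{enumerate}
\item $f$ maps $P_d$ increasingly onto a relatively open interval of $\psi(P'_{d'})$;
\item if $z\in P_d$ is not a vertex of $Q$, then $f(K)$ and $\psi(K')$ coincide near $f(z)$.
\end{enumerate}
\end{lemma}
\Proof
The conclusion is $\Lambda'$-invariant, and it passes from $f$ to $T_af$ for $a\in D_d$. By Remark~\ref{rem:back}, it suffices to prove it for $T_uf$ with one word $u$ in the digits $D_d$.

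Put $e=e_d$ and let $z\in P_d$ not be a vertex. Next to a bounded hole there is a cell $K_v$ such that the adjacent square in direction $e$ carries no cell, and both squares lie in $\Omega$. Near $\varphi_v(z)$ the sets $K$ and $K_v$ coincide. Writing $f=T_vg$, we see that $f(K)$ coincides near $f(z)$ with a copy of $K'$.

Extend $f|_K$ to $K+e$ by $f^+(x)=(E_ef)(x-e)$. The extended map is injective, because it has the form $g\varphi_w$ for a chart $g$ and a word $w$ with a neighbor $w+e$. The previous paragraph, applied to $E_ef$ and the direction $d+2$, shows that $f^+(K+e)$ also coincides near $f(z)$ with a copy of $K'$.

Choose $k$ large. Near $f(z)$, each of $f(K)$ and $f^+(K+e)$ is then a union of copies of $K'$ sitting in grid squares of level $k$. The two unions have no such copy in common, since $K\cap(K+e)$ is nowhere dense in $K$. Choose $z_1\in P_d$ close to $z$ such that $f(z_1)$ is not a vertex of this grid. Near $f(z_1)$, the sets $f(K)$ and $f^+(K+e)$ coincide with single copies $C$ and $C^+$ in adjacent squares.

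Comparing the condensation points of the intersections, we find that $f(P_d)$ coincides near $f(z_1)$ with a port of $C$. Since $f$ preserves orientation, it maps an arc of $O$ around $z_1$ onto an arc of the outer circle of $C$, preserving the counterclockwise order. So the conclusion holds for $T_uf$, with $\psi(K')=C$, whenever $u$ is a long word in $D_d$ with $z_1\in\varphi_u(P_d)$.
\eproof

The set $f(P_d)$ lies on a supporting line of $f(K)$ with outward normal $e_{d'}$. So $d'$ is determined by $f$ and $d$, and we denote it by $f_*(d)$.

\subsection{\emph{The size of a chart}}

For $X=K$ or $K'$, choose representatives $f_1,\dots,f_r$ of the classes in $\sF(X,K')$ and define
\[
\rho_X(x,y)=\prod_{j=1}^r|f_j(x)-f_j(y)|,\qquad x,y\in X.
\]
This function is continuous and vanishes exactly on the diagonal. Another choice of representatives multiplies it by a constant.

\begin{lemma}\label{lem:rho}
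There is $\lambda\in(0,1)$ such that $\rho_K(\varphi_ax,\varphi_ay)=\lambda\rho_K(x,y)$ for all $a\in D$. The same holds for $K'$, with a constant $\lambda'$.
\end{lemma}
\Proof
An equivariant bijection $B$ of $\sF$ satisfies $Bf_j=\psi_jf_{\pi(j)}$ for some $\psi_j\in\Lambda'$ and a permutation $\pi$. Let $\ind B$ be the sum of the logarithms of the ratios of the $\psi_j$. This is a homomorphism to the real numbers, and
\[
\rho_K(\varphi_ax,\varphi_ay)=\exp(\ind T_a)\,\rho_K(x,y).
\]
Take $a\in D_d$ and $b=a-(n-1)e_d$. The second relation in \eqref{eq:rel} gives $\ind T_a=\ind T_b$. The first, used along a chain from $b$ to $a$, gives $\ind T_a-\ind T_b=(n-1)\ind E_{e_d}$. So $\ind E_{e_d}=0$ for all $d$, and $\ind T_a$ does not depend on $a$. Finally, $\lambda<1$ because $\rho_K$ is continuous and vanishes on the diagonal.
\eproof

On a copy $C=\psi(K')$, where $\psi$ has ratio $(n')^{-j}$, define
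\[
\rho_C(\psi x,\psi y)=(\lambda')^j\rho_{K'}(x,y).
\]
By Lemma~\ref{lem:rho}, the restriction of $\rho_C$ to a cell $C_1$ of $C$ is $\rho_{C_1}$.

Let $f\in\sF$ satisfy \eqref{eq:chart} with $\psi(K')=C$. By Lemma~\ref{lem:inj}, the map $g\mapsto g\psi^{-1}f$ injects the classes of $\sF(K',K')$ into those of $\sF(K,K')$. Composition with a chart from $K'$ into $K$ gives an injection in the other direction. So the first injection is a bijection. Hence there is a number $\|f\|>0$ with
\begin{equation}\label{eq:size}
\rho_C(f(x),f(y))=\|f\|\,\rho_K(x,y),\qquad x,y\in K.
\end{equation}
This number does not depend on $C$, because any two choices of $C$ have a common cell inside $f(K)$. We have
\begin{equation}\label{eq:sizes}
\|T_af\|=\lambda\|f\|,\qquad\|E_ef\|=\|f\|,\qquad\|\psi f\|=(\lambda')^j\|f\|
\end{equation}
whenever $\psi\in\Lambda'$ has ratio $(n')^{-j}$. We say that two charts are in the same \emph{family} if the quotient of their sizes is an integer power of $\lambda'$. There are finitely many families. For the pair $(K',K')$ the identity has size $1$, and each $T_a$ preserves every family.

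\begin{lemma}\label{lem:unique}
If $f$ and $\tilde f$ are in the same family and $f_*(d)=\tilde f_*(d)$ for some $d$, then they are in the same class.
\end{lemma}
\Proof
By \eqref{eq:sizes} we may assume that $\|f\|=\|\tilde f\|$. Put $d'=f_*(d)$.

By Lemma~\ref{lem:port}, $f(P_d)$ is a compact and relatively open interval of a port of $\psi(K')$. So it is a finite union of ports of cells of any sufficiently small size. In particular, it begins with the port in direction $d'$ of a small cell $C$ of $\psi(K')$. The same holds for $\tilde f$, with a cell of the same size. After translating $\tilde f$ by an element of $\Lambda'$, we may assume that the two cells coincide.

Let $P$ be the port of $C$ in direction $d'$. Then $I=f^{-1}(P)$ and $\tilde I=\tilde f^{-1}(P)$ are initial intervals of $P_d$. By symmetry, assume that $\tilde I\subset I$. The map $\kappa=\tilde f^{-1}f:I\to I$ is increasing, and it preserves $\rho_K$ by \eqref{eq:size}. For $x\in I$ the sequence $\kappa^m(x)$ is monotone, so it converges. Therefore
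\[
\rho_K(\kappa(x),x)=\rho_K(\kappa^{m+1}(x),\kappa^m(x))\longrightarrow0,
\]
and $\kappa$ is the identity on $I$.

Choose $z\in I$ such that $z$ is not a vertex of $Q$ and $f(z)$ is not a vertex of the square of $C$. By Lemma~\ref{lem:port}(2), both $f(K)$ and $\tilde f(K)$ coincide with $C$ near $f(z)$. So $\tilde f^{-1}f$ is admissible from $K$ to $K$ near $z$. Its fixed points accumulate at $z$. By Proposition~\ref{prop:rigid}(1) it is the identity on a neighborhood of $z$ in $K$. Lemma~\ref{lem:inj} now gives $f=\tilde f$.
\eproof

\subsection{\emph{Angles and the proof of commutation}}

The space of ordered pairs of distinct points of $K$ is connected, since $K$ has no cut point. A chart $f$ extends to an orientation-preserving homeomorphism of $\bC$. Hence
\[
\theta_f(x,y)=\arg\frac{f(x)-f(y)}{x-y}
\]
has a continuous branch on this space. The branch is symmetric in $x$ and $y$, and unique up to $2\pi\bZ$.

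A chart together with a choice of branch is called a \emph{marked chart}. The group $\Lambda'$ acts on marked charts and leaves the branch unchanged. The operators $T_u$ act bijectively on marked charts by $\theta_{T_uf}(x,y)=\theta_f(\varphi_ux,\varphi_uy)$.

\begin{lemma}\label{lem:angle}
Let $f$ be a marked chart. On pairs of points of $P_d$, the function $\theta_f$ has a constant value $\frac{\pi}{2}\delta_f(d)$, where $\delta_f(d)$ is an integer. Moreover,
\[
\delta_f(d)\equiv f_*(d)-d\pmod4,\qquad\delta_f(d+1)\ge\delta_f(d)-1.
\]
\end{lemma}
\Proof
Put $d'=f_*(d)$ and fix $x\in P_d$. The set $K$ lies on one side of the line through $P_d$, and $f(K)$ lies on one side of the line through $f(P_d)$. So we can define continuous functions on $K\setminus\{x\}$ by
\[
\alpha_x(y)=\arg\frac{y-x}{e_{d+1}}\in[0,\pi],\qquad
\gamma_x(y)=\arg\frac{f(y)-f(x)}{e_{d'+1}}\in[0,\pi].
\]
Since $K\setminus\{x\}$ is connected,
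\begin{equation}\label{eq:angle}
\theta_f(x,y)=\tfrac{\pi}{2}\delta+\gamma_x(y)-\alpha_x(y)
\end{equation}
for an integer $\delta\equiv d'-d\pmod 4$ that does not depend on $y$. If $y\in P_d$, then $\gamma_x(y)=\alpha_x(y)$, because $f$ is increasing on $P_d$. By the symmetry of $\theta_f$, the integer $\delta$ does not depend on $x$ either.

Now take $x\in P_d$ and $y\in P_{d+1}$, neither of them a vertex. Then $\alpha_y(x)=\alpha_x(y)+\pi/2$. Using \eqref{eq:angle} at both points gives
\[
\tfrac{\pi}{2}\big(\delta_f(d+1)-\delta_f(d)\big)=\gamma_x(y)-\gamma_y(x)+\tfrac{\pi}{2}\ge-\tfrac{\pi}{2}.
\]
This proves the lemma.
\eproof

The next lemma says that the angles of two charts in one family never cross.

\begin{lemma}\label{lem:order}
Let $f$ and $\tilde f$ be marked charts in the same family. Then the sign of $\delta_{T_v\tilde f}(d)-\delta_{T_vf}(d)$ does not depend on the direction $d$ or on the word $v$, which may be empty.
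\end{lemma}
\Proof
\emph{Step 1.} Let $g\in\sF(K',K')$ be a marked chart in the family of the identity. We show that the sign of $\delta_{T_vg}(d)$ does not depend on $v$ or $d$.

If $g\in\Lambda'$, then $\theta_g$ is constant and there is nothing to prove. Otherwise no $T_vg$ lies in $\Lambda'$, by Lemma~\ref{lem:inj}. By Lemma~\ref{lem:unique}, no $\delta_{T_vg}(d)$ is then divisible by $4$. When $d$ increases by one, this integer drops by at most one, so $\lfloor\delta_{T_vg}(d)/4\rfloor$ does not decrease. As $d$ runs around a cycle, this integer part must have a value $k_v$ independent of $d$.

Adjacent cells $K'_v$ and $K'_{v+e}$ share a port, so $k_v=k_{v+e}$. For $a\in D'_d$, the port of $K'_{va}$ in direction $d$ lies in that of $K'_v$, so $k_{va}=k_v$. By Lemma~\ref{lem:cells}(2), $k_v$ is a constant $k$. All the numbers $\delta_{T_vg}(d)$ thus lie in the interval $(4k,4k+4)$, and so they have the same sign.

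\emph{Step 2.} Let $f_0$ be a chart satisfying \eqref{eq:chart} with $\psi$. Every word has an extension $u$ such that
\[
f_0(K_u)\subset C\subset f_0(K\cap\Omega)
\]
for some cell $C$ of $\psi(K')$. This property persists when $u$ is extended further. Since there are finitely many classes, one word $u$ serves for all charts $f_0$.

Write $f=T_uf_0$ and $\tilde f=T_u\tilde f_0$ as marked charts. Let $C=\psi_C(K')$ be the cell just found for $f_0$. Then $g=\tilde f_0f_0^{-1}\psi_C$ belongs to $\sF(K',K')$. By \eqref{eq:size} and \eqref{eq:sizes}, it lies in the family of the identity. Mark $g$ by
\[
\theta_g\big(\psi_C^{-1}f_0(x),\,\psi_C^{-1}f_0(y)\big)=\theta_{\tilde f_0}(x,y)-\theta_{f_0}(x,y).
\]

Fix $v$ and $d$. By Lemma~\ref{lem:port}, the set $(T_vf)(P_d)$ contains a port of an arbitrarily small copy of $K'$ that sits in a grid square and lies in $(T_vf)(K)\subset C$. A sufficiently small copy of this kind is a cell of $C$. Evaluating the last identity on two points of that port gives
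\[
\delta_{T_v\tilde f}(d)-\delta_{T_vf}(d)=\delta_{T_{v'}g}(d')
\]
for some word $v'$ and direction $d'$. Step 1 completes the proof.
\eproof

\begin{prop}\label{prop:thin}
If $K$ and $K'$ are thin, then the operators $E_e$ commute on $\sF$.
\end{prop}
\Proof
Let $\sG$ be the set of marked charts modulo $\Lambda'$. It is the disjoint union of finitely many families. By Lemma~\ref{lem:unique}, the map $f\mapsto\delta_f(0)$ is injective on each family. Its image is invariant under adding or subtracting $4$, since we may change the branch. So it makes each family an ordered set isomorphic to $\bZ$. By \eqref{eq:sizes} and Lemma~\ref{lem:order}, the $T_a$ permute the families by order isomorphisms.

For $e=e_d$, define $E_e=T_{u+e}T_u^{-1}$ on marked charts. The underlying chart $E_ef$ does not depend on $u$, by Lemma~\ref{lem:E}. Neither does its marking, because $\delta_{E_ef}(d+2)=\delta_f(d)$. So the relations \eqref{eq:rel} hold on $\sG$.

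Each $E_e$ maps every family onto itself and preserves its order. The $E_e$ are therefore shifts on each family, and they commute on $\sG$. By Lemma~\ref{lem:shift}(2) they act trivially on $\sG$.

Thus $E_ef=\psi f$ for some $\psi\in\Lambda'$. Since $\|E_ef\|=\|f\|$ and $\lambda'<1$, the map $\psi$ is a translation. The $E_e$ are equivariant and translations commute, so the $E_e$ commute on $\sF$.
\eproof

\section{Proofs of the main results}

By Corollary~\ref{cor:block} and Propositions~\ref{prop:affine} and \ref{prop:thin}, \emph{every chart between two carpets is affine}. We identify a chart with its affine extension. This extension is unique and invertible, since every nonempty relatively open subset of a carpet contains three non-collinear points. Writing $f=T_ug$ and $E_ef=T_{u+e}g$ with $g$ affine, we obtain
\begin{equation}\label{eq:Eaff}
(E_ef)(x)=f(x+e).
\end{equation}

\noindent{\bf Proof of Theorem~\ref{thm:local}.}
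After reflecting $K'$ if necessary, we may assume that $h$ preserves orientation near a given point $z\in U\cap K$. On a small disc about $z$, the map $h$ agrees with a quasiconformal homeomorphism of $\bC$ (see \cite[Chapter II, \S8]{LV}). Choose $k$ so that the squares of level $k$ containing $z$ lie in this disc.

For each cell $K_u\ni z$ of level $k$, the map $h\varphi_u$ is a chart. So $h$ is affine on $K_u$. By Lemma~\ref{lem:E} and \eqref{eq:Eaff}, adjacent cells give the same affine map. By Lemma~\ref{lem:cells}(3), $h$ agrees with one affine map on a neighborhood of $z$ in $K$. This affine map is a locally constant function of $z$, and $U\cap K$ is connected.
\eproof

\noindent{\bf Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:class}.}
Let $f:K\to K'$ be a quasisymmetric homeomorphism. Then $K'$ is a carpet. By Lemma~\ref{lem:quasi} and Theorem~\ref{thm:bonk}(1), $f$ extends to a quasiconformal map of the sphere. By Theorem~\ref{thm:local}, $f(x)=Lx+c$ on $K$ for an invertible real-linear map $L$.

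After reflecting $K'$ we may assume that $\det L>0$, so that $f$ is a chart. By Proposition~\ref{prop:finite}, $T_a^pf$ lies in the class of $f$ for some $p\ge1$. Hence $n^p=(n')^q$ for some $q\ge1$. Replacing the two systems by their iterates, we may assume that $n=n'$.

Put $\widetilde D=L(D)+(n-1)c$. Then
\[
nK'=\bigcup_{a\in D'}(K'+a)=\bigcup_{b\in\widetilde D}(K'+b).
\]
Let $s$ be the common dimension of $K$ and $K'$, and let $\nu=\sH^s|_{K'}$. Fractal squares satisfy the open set condition. So $\nu$ is finite and nonzero, and distinct cells of the same level meet in $\sH^s$-null sets \cite{Hu}. The affine map $f$ preserves null sets, so the overlaps in both unions are null. Hence
\[
\sum_{a\in D'}\nu(\,\cdot-a)=\sum_{b\in\widetilde D}\nu(\,\cdot-b).
\]
The Fourier transform of $\nu$ does not vanish near the origin. So the two digit sets have the same exponential sum near the origin, and $D'=\widetilde D$.

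The set $D$ contains horizontally adjacent digits and vertically adjacent digits. Therefore $Le_d\in\bZ[\mathrm i]\setminus\{0\}$ for each $d$. The set $K'\cap(K'+Le_d)$ is infinite by Lemma~\ref{lem:cells}(1), which forces $Le_d\in\{\pm1,\pm\mathrm i\}$. Thus $L$ is a symmetry of the lattice $\bZ[\mathrm i]$. Both carpets meet all four sides of $Q$, so $f(Q)=Q$. This proves the theorem.

Since $D'=\widetilde D$, the map $f$ also matches the two patterns. This gives (2)$\Rightarrow$(3) in Corollary~\ref{cor:class}. The implications (3)$\Rightarrow$(1)$\Rightarrow$(2) are clear.
\eproof

\noindent{\bf Proof of Corollary~\ref{cor:julia}.}
Suppose that a carpet $K$ is quasisymmetrically equivalent to the Julia set $J$ of a rational map $R$ of degree at least two. Extend the equivalence to a quasiconformal homeomorphism $F$ of $\hC$, and put $h=F^{-1}RF$. Then $h^{-1}(K)=K$, and $h$ is admissible near every point of $K$ outside a finite set $Z$.

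The set $K\setminus Z$ is connected. By Theorem~\ref{thm:local}, $h$ agrees on it with a single invertible affine map. So $R$ is injective on $J$ minus a finite set. This is impossible, since all but finitely many points of $J$ have at least two preimages in $J$.

Finally, a hyperbolic group whose boundary is a Sierpi\'nski carpet is infinite, and it acts on its boundary by quasisymmetric maps with finite kernel. By Theorem~\ref{thm:main}, $K$ has at most eight quasisymmetric self-homeomorphisms.
\eproof

\end{document}
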